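# On finite quotients of the multiplicative group of a division algebra: a proof without commuting graphs

Claude

*Autonomous unpublished manuscript*

## Introduction

In this paper we give a short proof of Segev's theorem on finite simple quotients of the multiplicative group $D^\#$ of a division algebra $D$. That theorem was aimed at the following conjecture.

CONJECTURE (A. Potapchik and A. Rapinchuk [9]). *If $D$ is a finite dimensional division algebra over a field, then no nonabelian finite simple group is a quotient of $D^\#$.*

Over a number field this statement is equivalent, by [9], to the Margulis–Platonov conjecture for $\mathrm{SL}_{1,D}$. That case is in turn an input to the recent preprint [8] on the general Margulis–Platonov conjecture.

The commuting graph $\Delta(X)$ of a finite group $X$ has the nonidentity elements as vertices, two of them being adjacent when they commute. It is *balanced* if there are vertices $x,y$ for which the five distances $d(x,y)$, $d(x,x^{\pm1}y)$, $d(y,x^{\pm1}y)$ all exceed $3$. The main theorem of [13] is:

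THEOREM A (Y. Segev). *Let $L$ be a nonabelian finite simple group whose commuting graph is balanced or has diameter greater than $4$. Then $L$ is not a quotient of $D^\#$ for any finite dimensional division algebra $D$ over any field.*

Segev and Seitz [14] verified the condition on $\Delta(L)$ for every $L$, using the classification of finite simple groups, and this settled the conjecture. Rapinchuk and Segev [11] recast the method in terms of valuations, assuming only that the diameter is at least $4$. Their route, for which see also [5], has two stages. An analysis of paths in the graph produces a valuation-like map on the kernel of $D^\#\to L$, and this map is then converted into a valuation of $D$. Rapinchuk, Segev and Seitz [12] refined both stages and, again using the classification, obtained:

THEOREM B (A. Rapinchuk, Y. Segev and G. Seitz). *Let $D$ be a finite dimensional division algebra over any field. Then every finite quotient of $D^\#$ is solvable.*

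For global fields, Rapinchuk [10] gave a shorter treatment of $\mathrm{SL}_{1,D}$, in which the classification enters through the $2$-generation of finite simple groups.

We prove Theorem B directly, and Theorem A is a special case. The proof uses no commuting graphs, no valuation-like maps and no classification. As far as we know, all earlier proofs of the conjecture and of Theorem B depend on the classification. We quote only the Hales–Jewett theorem and textbook facts, the main ones being listed in (1.5).

Here is the idea. Let $D^\#/N$ be nonabelian finite simple, and regard $x\in D$ as small if $1-x\in N$. Consider the identities
$$1-x-y=(1-t-y)+(t-x),$$
$$1-xy=(t-x)t^{-1}+x(t^{-1}-y),$$
$$1-ab=(1-a)+a(1-b).$$
Since $D^\#/N$ has trivial center, the first two show that this notion of smallness generates a ring topology. The third shows that a product of two central elements can be very small only if one factor is small. The topology on the center therefore comes from an absolute value, and we can descend to a residue algebra.

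Several ingredients are borrowed, although we prove each of them here. Statement (1.3) is Turnwald's [16]; see also [2]. The commutation rule (2.1)(1) is Segev's, and so is the argument for (2.2)(3); see [13, 2.1, 2.9, 2.10]. For commutative fields, topologies built from a multiplicative subgroup go back to J. Koenigsmann; see [4]. Statement (3.1) is a form of the theorem of Kowalsky–Dürbaum and Fleischer on V-topologies [6, Appendix B]. The plan of proving that $N$ is open and then passing to a residue algebra comes from [11] and [12]. Our contribution is the test (2.1)(2), its use in (2.2)(1) and (2.2)(2), and the observation that (2.2) already gives a V-topology on the center. This replaces all the work on the commuting graph.

The *proof is organized* as follows. Section 1 contains preliminaries. In Section 2, which is the heart of the paper, we construct the topology. In Section 3 we obtain the absolute value, and in Section 4 we carry out the descent.

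## 1. Notation and preliminaries

(1.1) *Notation.* (1) Sums, products and inverses of subsets of a ring are taken elementwise. We write $a^t=t^{-1}at$.

(2) For a field $F$, we let $\delta(F)$ be the transcendence degree of $F$ over its prime field, increased by $1$ if $F$ has characteristic $0$. Finite extensions do not change $\delta$.

(1.2) THEOREM (A. Hales and R. Jewett [7]). *Given a finite set $A$ and an integer $r\ge 1$, there is an integer $k$ with the following property. For every coloring of $A^k$ with $r$ colors, one can choose a nonempty set $I$ of coordinates, and fix the entries outside $I$, so that the $|A|$ resulting words which are constant on $I$ all have the same color.*

(1.3) *Let $D$ be an infinite division ring, $N$ a subgroup of finite index in $D^\#$, and $A\subseteq D$ a finite set. Then $1-cA\subseteq N$ for some $c\in D^\#$.*

*Proof.* We may assume that $0,1\in A$. Color $D$ by the left cosets of $N$, giving $0$ a color of its own, and take $k$ from (1.2). As $D$ is infinite, we can choose $\lambda_1,\dots,\lambda_k\in D$ successively so that no nonempty subsum vanishes. Give $(a_1,\dots,a_k)\in A^k$ the color of $\sum\lambda_ia_i$.

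By (1.2), some set $u+\lambda A$ is monochromatic, where $\lambda=\sum_{i\in I}\lambda_i\ne0$. This set contains $u$ and has more than one element. Hence $u\neq0$ and $u+\lambda A\subseteq uN$. Take $c=-u^{-1}\lambda$. ∎

(1.4) *Let $F$ be a field with $\delta(F)<\infty$. Then*

(1) *If $O\ne F$ is a valuation ring of $F$ with maximal ideal $\mathfrak m$, then $\delta(O/\mathfrak m)<\delta(F)$.*

(2) *Every strictly ascending chain of valuation rings of $F$ is finite.*

*Proof.* Let $x_1,\dots,x_r\in O$ have residues which are algebraically independent over the prime field. Suppose first that $F$ and $O/\mathfrak m$ have different characteristics. A polynomial relation among the $x_i$ with coprime integer coefficients would reduce to a nontrivial relation. So there is none, and $r\le\delta(F)-1$.

Suppose the characteristics agree, and let $0\ne y\in\mathfrak m$. A nontrivial relation among $x_1,\dots,x_r,y$ over the prime field, divided by the lowest power of $y$ occurring in it, would again reduce to a nontrivial relation. So these $r+1$ elements are algebraically independent. This proves (1).

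Let $O\subsetneq O'$ be valuation rings, with maximal ideals $\mathfrak m,\mathfrak m'$. Then $O/\mathfrak m'$ is a proper valuation ring of $O'/\mathfrak m'$ with residue field $O/\mathfrak m$. By (1), $\delta(O/\mathfrak m)<\delta(O'/\mathfrak m')\le\delta(F)$, and (2) follows. ∎

(1.5) *Standard facts.* See [3] for (1) and (2), and the first chapters of [6] and [15] for (3).

(1) Finite division rings are commutative. Let $D$ be a division algebra of finite dimension over its center $F$. Every $F$-linear map $D\to D$ has the form $x\mapsto\sum a_ixb_i$. For a field $K\supseteq F$ we have $D\otimes_FK\simeq M_m(E)$, with $E$ a finite dimensional division $K$-algebra.

(2) Let $E$ be a division ring and $m\ge2$. The matrices $1+xe_{ij}$ ($x\in E$, $i\ne j$) generate a normal subgroup of $\mathrm{GL}_m(E)$ with abelian quotient.

(3) Let $K$ be a field which is complete for a nontrivial absolute value, and let $E$ be a finite dimensional division $K$-algebra. If the absolute value is archimedean, then $K$ is $\mathbb R$ or $\mathbb C$ as a topological field. Otherwise it extends to a nonarchimedean absolute value on $E$, which defines the product topology of the $K$-space $E$. In this case $\bar E=\{a:|a|\le1\}/\{a:|a|<1\}$ is a finite dimensional division algebra over the residue field of $K$.

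## 2. The topology defined by $N$

In this section $D$ is a division algebra of finite dimension over its center $F$, and $N$ is a normal subgroup of finite index in $G=D^\#$. As in [13], we write $G^*=G/N$ and $a^*=Na$. We assume:

(H) *$G^*\neq1$, and every nontrivial normal subgroup of $G^*$ has trivial centralizer.*

Every nonabelian simple group has this property. By (H), the center of $G^*$ is trivial. Hence $-1\in N$. Also $D$ is not commutative, so it is infinite.

Applying (1.3) to a transversal $A$ of $N$ in $G$, we obtain a transversal $T=cA$ such that
$$1-T\subseteq N.$$
We fix such a $T$.

(2.1) (1) *If $a,b\in G$ and $a+b\in N$, then $a^*$ and $b^*$ commute.*

(2) *If $z\in D$ lies in $N+C$ for every coset $C$ of $N$ in $G$, then $z\in N$.*

*Proof.* For (1), put $n=a+b$. Then $n^{-1}a=1-n^{-1}b$ commutes with $n^{-1}b$, and these elements have images $a^*$ and $b^*$.

For (2), any coset $C\ne N$ shows that $z\ne0$, because $-1\in N$. For each $C$ there is $a\in C$ with $z+(-a)\in N$. By (1), $z^*$ commutes with $(-a)^*=C$. Thus $z^*$ is central, so $z^*=1$. ∎

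*Definition.* Let $W=1-N$. For a finite nonempty set $S\subseteq G$, let
$$W(S)=\bigcap_{s\in S}sW=\{x\in D:\ s-x\in Ns\text{ for all }s\in S\}.$$

Note that $0\in W$, that $1\notin W$, and that $W$ is invariant under conjugation. In particular $aW(S)=W(aS)$ and $W(S)a=W(Sa)$ for all $a\in G$.

(2.2) (1) $W(T)+W(1-T)\subseteq W$.

(2) $W(T)\,W(T^{-1})\subseteq W$.

(3) *If $a,b\in D\setminus W$, then $a^tb\notin W$ for some $t\in T$.*

*Proof.* Let $x\in W(T)$ and $y\in W(1-T)$. For all $t\in T$ we have $1-t\in N$, and so
$$1-x-y=(1-t-y)+(t-x)\in N+Nt.$$
Now (1) follows from (2.1)(2).

Next let $x\in W(T)$ and $y\in W(T^{-1})$. We may assume that $x\ne0$. For all $t\in T$,
$$1-xy=(t-x)t^{-1}+x(t^{-1}-y)\in N+Nxt^{-1}.$$
As $Nxt^{-1}$ runs through all cosets of $N$, (2) also follows from (2.1)(2).

For (3), suppose that $a^tb\in W$ for all $t\in T$. We have $a,b\ne0$, since $0\in W$. We have $a,b\neq1$, since neither $b$ nor $a^t$ lies in $W$. Now
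$$(1-a^t)+a^t(1-b)=1-a^tb\in N.$$
By (2.1)(1), $(1-a^t)^*$ commutes with $(a^t)^*(1-b)^*$. It also commutes with $(a^t)^*$, and hence with $(1-b)^*$. As $t$ varies, $(1-a^t)^*$ runs through the conjugacy class of $(1-a)^*$. Thus $(1-b)^*$ centralizes the normal closure of $(1-a)^*$. Both elements are nontrivial, because $a,b\notin W$. This contradicts (H). ∎

*Definition.* A *V-topology* on a field is a nondiscrete Hausdorff ring topology such that

(V) *for each neighborhood $U$ of $0$ there is a neighborhood $U'$ of $0$ such that $xy\in U'$ implies $x\in U$ or $y\in U$.*

(2.3) THEOREM. (1) *The sets $W(S)$ form a base of neighborhoods of $0$ for a nondiscrete Hausdorff ring topology on $D$, in which $N$ is open.*

(2) *Give $F$ the subspace topology. Then any $F$-basis identifies $D$ homeomorphically with $F^{[D:F]}$.*

(3) *The topology on $F$ is a V-topology.*

*Proof.* The sets $W(S)$ contain $0$, and their family is closed under finite intersections. Multiply (2.2)(1) and (2.2)(2) on the left by each $s\in S$. This gives
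$$W(ST)+W(S(1-T))\subseteq W(S),\qquad W(ST)\,W(T^{-1})\subseteq W(S).$$
Also $aW(a^{-1}S)=W(S)=W(Sa^{-1})a$ for every $a\in G$, including $a=-1$. These are the axioms for a base of neighborhoods of $0$ in a topological ring.

The topology is Hausdorff, since $s\notin sW$ for $s\in G$. It is not discrete, since (1.3) with $A=S^{-1}$ provides a nonzero $c\in W(S)$. The group $N=1-W$ is a neighborhood of $1$, so it is open. This proves (1).

The map $F^{[D:F]}\to D$ given by a basis is continuous. The coordinate functions $D\to F\subseteq D$ have the form $x\mapsto\sum a_ixb_i$, by (1.5)(1), so they are continuous too. This proves (2), and shows that $F$ is not discrete.

It remains to check (V) for $U=F\cap W(S)$. Let
$$S'=\{s_2s_1^t:\ s_1,s_2\in S,\ t\in T\},\qquad U'=F\cap W(S').$$
Let $x,y\in F\setminus U$, and choose $s_1,s_2\in S$ with $s_1^{-1}x\notin W$ and $s_2^{-1}y\notin W$. Since $x$ is central, (2.2)(3) gives $t\in T$ such that
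$$(s_2s_1^t)^{-1}xy=(s_1^{-1}x)^t(s_2^{-1}y)\notin W.$$
Hence $xy\notin U'$. ∎

## 3. The construction of an absolute value

This section concerns commutative fields only. Its result is classical, and a reader who knows the theorem of Kowalsky–Dürbaum and Fleischer may go on to Section 4. We give a direct proof of the case we need.

(3.1) *Let $F$ be a field with $\delta(F)<\infty$. Then every V-topology on $F$ is defined by a nontrivial absolute value.*

*Proof.* All neighborhoods are neighborhoods of $0$.

*Step* 1. *There is a neighborhood $R$ such that $1\in R$, $RR\subseteq R$, and the sets $\lambda R$ ($\lambda\in F^\#$) form a base of neighborhoods.*

Choose a neighborhood $B$ with $1\notin BB$, and let $R=\{x\in F:xB\subseteq B\}$. Clearly $1\in R$ and $RR\subseteq R$. Let $U\subseteq B$ be a neighborhood, and take $U'$ from (V). If $x\in U'$ and $0\ne b\in B$, then $x=b^{-1}(bx)$ and $b^{-1}\notin U$, so $bx\in U$. Thus $U'B\subseteq U$. The case $U=B$ shows that $R$ is a neighborhood. For general $U$, any nonzero $x\in U'$ and $b\in B$ give $xbR\subseteq xB\subseteq U$.

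*Step* 2. *There is a nonzero $e\in R$ such that*

(i) $eR\pm eR\subseteq R$;

(ii) *$xy\in eR$ implies $x\in R$ or $y\in R$*;

(iii) $F=\bigcup_{k\ge0}e^{-k}R$.

By Step 1 and (V), some $e\neq 0$ satisfies (i) and (ii). Any such $e$ lies in $R$, by (i). The ascending union $O_e=\bigcup_{k\ge0}e^{-k}R$ is then a subring of $F$, again by (i). It is a valuation ring, since (ii) applied to $x\cdot ex^{-1}$ gives $x\in R$ or $x^{-1}\in e^{-1}R$.

By (1.4)(2), we may choose $e$ so that $O_e$ is maximal among the rings obtained in this way. Let $x\in F^\#$, and take a nonzero $f\in eR\cap x^{-1}R$. As $fR\subseteq eR$, the element $f$ also satisfies (i) and (ii). The ring $O_f$ contains $R$, $e^{-1}$ and $x$. By maximality $x\in O_f=O_e$, which proves (iii).

*Step* 3. *The absolute value.*

For $\lambda\in F^\#$, (iii) gives $\lambda^{-1}\in e^{-k}R$ for some $k$, and so $e^kR\subseteq\lambda R$. Hence the descending chain $e^kR$ ($k\in\mathbb Z$) is a base of neighborhoods, with union $F$ and intersection $\{0\}$. For $x\ne0$ let
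$$w(x)=\max\{k\in\mathbb Z:x\in e^kR\}.$$
Whenever the arguments are nonzero, we have
$$w(x)+w(y)\le w(xy)\le w(x)+w(y)+2,\qquad w(x+y)\ge\min\{w(x),w(y)\}-1.$$
The first inequality holds because $RR\subseteq R$. The second is (ii), applied to $e^{-w(x)-1}x$ and $e^{-w(y)-1}y$, which lie outside $R$. The third is (i).

It follows that $2^{-k}w(x^{2^k})$ increases by an amount between $0$ and $2^{-k}$ when $k$ is replaced by $k+1$. So this sequence has a limit $v(x)$, and
$$w(x)\le v(x)\le w(x)+2,\qquad v(xy)=v(x)+v(y),\qquad v(x+y)\ge\min\{v(x),v(y)\}-3.$$
Put $|x|=2^{-v(x)/3}$ and $|0|=0$. Then $|\cdot|$ is multiplicative and $|x+y|\le2\max\{|x|,|y|\}$.

The triangle inequality follows by Artin's argument [1, Chapter 1]. By repeated halving, a sum of $k$ terms has size at most $2k$ times that of its largest term. In particular $|k\cdot1|\le2k$, and the binomial theorem gives
$$|x+y|^n\le4(n+1)(|x|+|y|)^n.$$
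Take $n$-th roots and let $n\to\infty$.

Since $v-w$ is bounded, $|\cdot|$ defines the given topology. It is nontrivial because that topology is not discrete. ∎

## 4. The residue algebra and the proof of Theorems A and B

(4.1) *Let $K$ and $E$ be as in* (1.5)(3). *Let $\pi:\mathrm{GL}_m(E)\to X$ be a homomorphism with open kernel onto a finite nonsolvable group. Then $m=1$, the absolute value is nonarchimedean, and $\bar E^\#$ has a finite nonsolvable quotient.*

*Proof.* Suppose $m\ge2$. For $\lambda\in K^\#$, a diagonal matrix conjugates $1+xe_{ij}$ to $1+\lambda xe_{ij}$, and the latter lies in $\ker\pi$ when $|\lambda|$ is small. So $X$ is abelian by (1.5)(2), a contradiction. Hence $m=1$, and $E$ is not commutative.

If the absolute value were archimedean, $E$ would be a real vector space of dimension greater than $1$. Then $E^\#$ would be connected and $X$ would be trivial. So the absolute value is nonarchimedean, and it extends to $E$.

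Consider the subgroups
$$U=\{a\in E:|a|=1\},\qquad P_r=\{a\in E:|a-1|\le r\}\quad(0<r<1),\qquad P=\bigcup_{r<1}P_r.$$
The group $E^\#/U$ is abelian, and $U/P\simeq\bar E^\#$. For $a,b\in P_r$,
$$|a^{-1}b^{-1}ab-1|=|ab-ba|=|(a-1)(b-1)-(b-1)(a-1)|\le r^2.$$
Thus $[P_r,P_r]\le P_{r^2}$. Since $\ker\pi$ is open, some term of the derived series of $P_r$ lies in $\ker\pi$. As $X$ is finite, $\pi(P)=\pi(P_r)$ for some $r$, so $\pi(P)$ is solvable. Also $X/\pi(U)$ is abelian. Hence $\pi(U)/\pi(P)$ is not solvable, and it is a quotient of $\bar E^\#$. ∎

*Proof of Theorem* B. By a *counterexample* we mean a division algebra $D$, finite dimensional over its center $F$, such that $D^\#$ has a finite nonsolvable quotient. Suppose one exists.

Then one exists with $\delta(F)<\infty$. Indeed, fix an $F$-basis of $D$ containing $1$, and a finite subset of $D^\#$ mapping onto the quotient. Let $F_0$ be the subfield of $F$ generated by the structure constants of the basis and by the coordinates of the elements of this subset. The $F_0$-span of the basis is a finite dimensional $F_0$-algebra without zero divisors, hence a division algebra. Its multiplicative group maps onto the same quotient, and its center is finite over $F_0$.

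Choose a counterexample $D$ with $\delta(F)$ minimal. Then choose $N\triangleleft G=D^\#$ with $G^*=G/N$ nonsolvable of least finite order, so that all proper quotients of $G^*$ are solvable.

We check (H). Suppose that a normal subgroup $Y\ne1$ of $G^*$ has centralizer $Z\ne1$. Then $Y\cap Z$ is abelian, and $G^*/(Y\cap Z)$ embeds in the solvable group $G^*/Y\times G^*/Z$. This makes $G^*$ solvable, which it is not. So (H) holds.

Give $D$ the topology of (2.3). By (2.3)(3) and (3.1), the topology on $F$ is defined by a nontrivial absolute value. Let $K$ be the completion of $F$, and give
$$D\otimes_FK\simeq M_m(E)$$
the product topology. By (2.3)(2), $D$ with its topology is a dense subspace of this algebra. Hence $G$ is a dense subgroup of the topological group $\hat G=\mathrm{GL}_m(E)$.

Let $\hat N$ be the closure of $N$ in $\hat G$. By (2.3)(1), $N=G\cap\Omega$ for an open set $\Omega\subseteq\hat G$. By density $\Omega\subseteq\hat N$, so $\hat N$ is an open subgroup and $\hat G=G\hat N$. As $G$ normalizes $\hat N$, it follows that $\hat N\triangleleft\hat G$. The open subgroup $N$ is closed in $G$, so $G\cap\hat N=N$. Therefore $\hat G/\hat N\simeq G^*$.

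By (4.1), the absolute value is nonarchimedean and $\bar E$ is a counterexample. Its center is a finite extension of the residue field of $K$, which is also the residue field of $F$. By (1.4)(1), $\delta(Z(\bar E))<\delta(F)$. This contradicts the choice of $D$. ∎

*Proof of Theorem* A. The group $L$ is finite and not solvable, so by Theorem B it is not a quotient of $D^\#$. ∎
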